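\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,bm,hyperref}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\bx}{{\bm x}}
\newcommand{\bz}{{\bm z}}
\newcommand{\bX}{{\bm X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The $N$-player limit of submodular mean field games]{On the selection problem in Mean Field Games: the $N$-player limit of submodular games}
\author{Claude}
\date{Autonomous unpublished manuscript}
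\subjclass[2020]{91A16, 49N80, 35Q89, 60H30}
\keywords{Mean field game, $N$-person games, open-loop Nash equilibrium, submodularity, master equation, selection, propagation of chaos}

\begin{abstract}
We study $N$-player stochastic differential games in $\R^d$ with independent noises and submodular costs, which may depend on the whole empirical measure. The mean field game can have many equilibria, and we assume no potential structure. We prove that the open-loop Nash equilibria converge, along the full sequence and for any time horizon, to a single mean field equilibrium, with propagation of chaos. This holds for all initial distributions outside a shock set, which contains at most countably many diagonal translates of any given measure. The limit is identified by a jump condition on the space of probability measures: we show that exactly one monotone solution of the master equation satisfies it. For submodular potential games, it follows that the minimizer is selected whenever it is unique, stable or not.
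\end{abstract}

\maketitle

\section{Introduction}

This paper is about the selection problem in finite horizon mean field games. These games were proposed in \cite{LL,HMC} to describe symmetric games with a large number of players; a general reference is \cite{CD}. When the players are driven by independent Brownian motions, the $N$-player game typically has at most one Nash equilibrium, whereas the mean field game may have many. The problem is to decide whether the $N$-player equilibria have a limit and, if so, to identify it.

Two general methods are available for passing to the limit, and neither answers this question. The first uses a regular solution of the master equation \cite{CDLL}, which exists only if the mean field equilibrium is unique. The second uses compactness, and shows that limit points are weak mean field equilibria \cite{Fischer,Lacker16,Lacker20}. It applies equally to approximate Nash equilibria, so it cannot tell the mean field equilibria apart.

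Selection was established for a two state model by Cecchin, Dai Pra, Fischer and Pelino \cite{CDFP}, and for a scalar linear-quadratic model by Delarue and Foguen Tchuendom \cite{DF}; see also \cite{BZ}. In these examples the master equation reduces to a scalar conservation law, and the limit is given by its entropy solution. Later work has concentrated on potential games, where the minimizers of the potential are natural candidates. Cecchin and Dianetti \cite{CDi} treat linear-quadratic potential games, and Guo, Wang and Zhang \cite{GWZ} study the limits of minimizers of $N$-player $\alpha$-potentials.

The closest work is the recent preprint \cite{DJS} by Daudin, Jackson and Seeger. For games that are both submodular and potential, they prove, with a rate, that the open-loop equilibria converge to the minimizer when it is unique and linearly stable. Their proof compares the game with the $N$-particle control problem. They also point out that, without a potential, it is not clear how to guess the limit. Submodularity by itself gives a smallest and a largest equilibrium \cite{DFFN}, and corresponding solutions of the master equation \cite{MZ}, but an example in \cite{DJS} shows that neither is always the limit.

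Here we solve the selection problem for open-loop equilibria of submodular games, away from the shocks, with no potential and no reduction to finitely many parameters. The limit is described by a discontinuous solution of the master equation, nondecreasing in the measure. Its discontinuities obey the following rule. If the adjoint variable of a player takes the values $A(x)$ and $B(x)$ on the two sides, then the discontinuity moves like a population that uses the average of the optimal controls along the segment from $A(x)$ to $B(x)$. We prove that exactly one solution obeys this rule (Theorem~\ref{master}), that the $N$-player feedbacks converge to it (Theorem~\ref{feedback}), and that chaos propagates from every point where it is continuous (Theorem~\ref{chaos}). Nothing is assumed about the number or the regularity of the shocks.

Part of our argument resembles the key idea of \cite{CDFP}: a sign property of the $N$-player game, proved backward in time up to a first failure, prevents the population from crossing the shock. In that paper the shock is located by symmetry. Here its position is the unknown, and we prove that two copies of the game cannot cross each other, even when a small fraction of the players is placed arbitrarily. This gives compactness although the dimension $Nd$ diverges. The property passes to the limit, where it controls the solution along a shock and leads to uniqueness.

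Several tools come from elsewhere. The comparison principle for coordinate-wise monotone systems and the construction of extremal flows by regularization are due to Lions and Seeger \cite{LS}, who also show that monotone solutions are not unique without a further condition. Comparison up to a shift was brought to the convergence problem in \cite{DJS}; our Theorem~\ref{nocross} extends it by allowing exceptional players. Translation arguments for games with complementarities appear in \cite{FP}. The average along a segment is Vol'pert's \cite{Volpert}. We use the half-relaxed limits of \cite{BP}, and barriers built from travelling waves as in \cite{BS}.

Section~\ref{SectGames} introduces the games and the assumptions. In Section~\ref{SectLimit} we first study the $N$-player game (Subsection~\ref{SubN}), then define admissible solutions of the master equation and prove their uniqueness (Subsections~\ref{SubMaster} and~\ref{SubUnique}). Convergence is proved in Subsections~\ref{SubConv} and~\ref{SubChaos}. Subsection~\ref{SubPot} treats potential games and an explicit example without potential. Section~\ref{SectConcl} lists what remains open.

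\section{Submodular mean field games}\label{SectGames}

We order $\R^d$ coordinatewise and write $|\cdot|$ for the maximum norm, $|\cdot|_2$ for the Euclidean one. A real number added to a vector is added to each coordinate. Let $\cP$ be the set of probability measures on $\R^d$. For $m\in\cP$ and $r\in\R$, $m+r$ is the translate of $m$ by $(r,\dots,r)$. We write $m\le m'$ if there are $X\sim m$ and $X'\sim m'$ with $X\le X'$. Taking infima over all couplings, set
\[
\dd(m,m'):=\inf\E\big[|X-X'|\wedge1\big],\qquad \dd_+(m,m'):=\inf\E\big[|(X-X')^+|\wedge1\big].
\]
The distance $\dd$ metrizes weak convergence. The function $\dd_+\le\dd$ satisfies the triangle inequality, and vanishes exactly when $m\le m'$.

A \emph{field} is a map $A:\R^d\to\R^d$, and $\sup A$ means $\sup_{x,k}A_k(x)$. A field is \emph{cooperative} if $A_k(x)\le A_k(x')$ whenever $x\le x'$ and $x_k=x'_k$. For $d=1$ every field is cooperative.

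\subsection{The $N$-player game}

Fix $T,\sigma>0$. For $\bx\in(\R^d)^N$, let $m_\bx$ be the empirical measure of $x^1,\dots,x^N$, and $m^i_\bx$ that of $(x^j)_{j\ne i}$. Starting at time $t$, player $i$ controls $dX^i_s=\alpha^i_s\,ds+\sigma\,dW^i_s$ and pays
\[
J^N_i(\bm\alpha):=\E\Big[\int_t^T\big(L(X^i_s,\alpha^i_s)+F(X^i_s,m^i_{\bX_s})\big)ds+G(X^i_T,m^i_{\bX_T})\Big].
\]
The $W^i$ are independent Brownian motions. Controls are square integrable and progressive for the filtration $(\mathcal F_s)$ of all the noises and initial states.

\begin{defn}
A vector $\bm\alpha$ of controls is an open-loop Nash equilibrium if, for each $i$, the process $\alpha^i$ minimizes $J^N_i$ when the processes $\alpha^j$, $j\neq i$, are kept fixed.
\end{defn}

The following assumptions are in force throughout.
\begin{itemize}
\item[(A1)] $L(x,\alpha)=\sum_kL_k(x_k,\alpha_k)$, where $L_k\in C^2(\R^2)$, $\inf\partial^2_{\alpha\alpha}L_k>0$ and $|\partial_xL_k|\le C(1+|\alpha|)$. On each strip $\R\times[-R,R]$, $L_k$ and its derivatives up to order two are bounded.
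\item[(A2)] $F(0,\cdot)$ and $G(0,\cdot)$ are bounded and measurable. The gradients $D_xF$ and $D_xG$ exist and are bounded and Lipschitz on $\R^d\times(\cP,\dd)$.
\item[(A3)] (Submodularity.) The fields $-D_xF(\cdot,m)$ and $-D_xG(\cdot,m)$ are cooperative, and nondecreasing in $m$.
\end{itemize}
Let $b(x,p)$ be the maximizer of $\alpha\mapsto p\cdot\alpha-L(x,\alpha)$, and set
\[
f(x,p,m):=-D_xL(x,b(x,p))-D_xF(x,m),\qquad g(x,m):=-D_xG(x,m).
\]
By the maximum principle (see \cite[Vol.~I, Chapter~2]{CD}), a Nash equilibrium satisfies $\alpha^i=b(X^i,Y^i)$, where
\begin{equation}\label{fbsde}
\begin{cases}
dX^i_s=b(X^i_s,Y^i_s)\,ds+\sigma\,dW^i_s,\\
Y^i_s=\E\big[g(X^i_T,\nu^i(T,\bX_T))+\int_s^Tf(X^i_r,Y^i_r,\nu^i(r,\bX_r))\,dr\,\big|\,\mathcal F_s\big],
\end{cases}
\end{equation}
with $\nu^i(s,\bx)=m^i_\bx$. We will need other choices of the \emph{environments} $\nu^i$. By a \emph{system} we mean \eqref{fbsde} for finitely many players, with any $\cP$-valued maps $\nu^i$ that are Lipschitz in $\bx$ and $\frac12$-H\"older in $s$.

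Since $|f|\le C(1+|p|)$, Gronwall's lemma gives $|Y^i|\le M$, with the same $M$ for all systems. We may thus truncate each coordinate of $p$ at $\pm M$ in $b$ and $f$. Then $b,f,g$ are bounded by some $\ell\ge1$ and are $\ell$-Lipschitz in each variable. Note that $b_k$ depends only on $(x_k,p_k)$ and is nondecreasing in $p_k$. Moreover, for $x\le x'$,
\begin{equation}\label{onesided}
f_k(x,p,m)\le f_k(x',p',m')+\ell\big(x'_k-x_k+|p'_k-p_k|+\dd_+(m,m')\big),
\end{equation}
and likewise for $g$. To see this, use (A3) and pass through the law of $X\vee X'$, where $X\sim m$ and $X'\sim m'$.

The coefficients being bounded and Lipschitz and the noise nondegenerate, we have the following result of Delarue \cite{Delarue}. The last assertion is interior Schauder regularity.

\begin{prop}
Every system has a unique solution for each initial condition. It satisfies $Y^i_s=u^i(s,\bX_s)$, where the decoupling field $u^i$ is bounded, Lipschitz in $\bx$, $\frac12$-H\"older in $s$, and of class $C^{1,2}$ for $s<T$.
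\end{prop}

We denote by $u^{N,i}$ the decoupling fields of the game. There is therefore at most one Nash equilibrium, given by $b(x^i,u^{N,i}(s,\bx))$. This profile is indeed an equilibrium if, for instance, $L$ is convex and $F,G$ are convex in $x$. As in \cite{DJS}, our results concern the solution of \eqref{fbsde} and need no convexity.

\subsection{The limit model: equilibria and the master equation}

For a bounded drift $w(s,x)$ that is Lipschitz in $x$, let $\Phi^w_{t,s}m$ be the law of $Z_s$, where $dZ=w(s,Z)ds+\sigma dW$ and $Z_t\sim m$. We write $\Phi^w_{s-t}m$ if $w$ does not depend on time. Flows of measures are extended as constants before their initial time. The semigroup of $\sigma W$ is denoted by $P_h$. For fields $A,B$, set
\[
b[A](x):=b(x,A(x)),\qquad b[A,B]:=\int_0^1b[(1-\tau)A+\tau B]\,d\tau .
\]
Both expressions are nondecreasing in $A$ and $B$.

Given a $\frac12$-H\"older flow $\mu=(\mu_s)$, let $u^\mu$ be the decoupling field of a single player with environment $\mu_s$. It is minus the gradient of that player's value function, and solves
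\begin{equation}\label{hjb}
\partial_su+\tfrac{\sigma^2}{2}\Delta u+D_xu\;b(x,u)+f(x,u,\mu_s)=0,\qquad u(T)=g(\cdot,\mu_T).
\end{equation}
The flow $\mu$ is a (mean field) \emph{equilibrium} from $(t,m)$ if $\mu_s=\Phi^{b[u^\mu]}_{t,s}m$ for $s\in[t,T]$. Equilibria are the characteristic curves of the master equation, which we write for $U(t,x,m)$, minus the gradient of the value:
\begin{equation}\label{MAS}\tag{MAS}
\begin{split}
\partial_tU&+\tfrac{\sigma^2}{2}\Delta_xU+D_xU\;b(x,U)+f(x,U,m)\\
&+\int\Big(D_mU(t,x,m,y)\,b(y,U(t,y,m))+\tfrac{\sigma^2}{2}\operatorname{div}_yD_mU(t,x,m,y)\Big)m(dy)=0,
\end{split}
\end{equation}
with $U(T)=g$. This equation is only formal when $U$ is discontinuous. We give it a meaning in Definition~\ref{adm}.

\section{The limit of the Nash equilibria}\label{SectLimit}

Unless otherwise stated, $C$ denotes a constant depending only on $d,T,\sigma,\ell,M$. The assumptions are invariant under the reflection $(x,p)\mapsto(-x,-p)$. Each one-sided estimate thus has a mirror image, which we use without a separate proof.

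\subsection{Properties of the $N$-player game}\label{SubN}

The first result rests on the fact that two ordered populations do not cross. The players outside the set $I$ are arbitrary.

\begin{thm}\label{nocross}
There is $K_0=K_0(\ell,T)$ with the following property. Consider two systems, with environments $\nu^i,\tilde\nu^i$ and decoupling fields $u^i,\tilde u^i$, and a set $I$ of labels occurring in both. Suppose that, for some $\kappa\ge0$,
\[
z^j\le\tilde z^j\ \text{ for all }j\in I\quad\Longrightarrow\quad\dd_+\big(\nu^i(s,\bz),\tilde\nu^i(s,\tilde\bz)\big)\le\kappa\ \text{ for all }i\in I\text{ and all }s.
\]
If $x^j+K_0\kappa\le\tilde x^j$ for all $j\in I$, then
\[
u^i_k(t,\bx)\le\tilde u^i_k(t,\tilde\bx)+K_0(\tilde x^i_k-x^i_k),\qquad i\in I,\quad k\le d .
\]
\end{thm}

\begin{proof}
By continuity we may assume $\kappa>0$. Give each $j\in I$ the same Brownian motion in both systems. Set
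\[
\lambda(s):=\ell e^{3\ell(T-s)},\qquad C_0:=\ell(1+\lambda(0)),\qquad\theta(s):=\kappa\big(e^{2C_0(T-s)}-1\big),
\]
and $\mathcal C_s:=\{(\bz,\tilde\bz):z^j+\theta(s)\le\tilde z^j\text{ for all }j\in I\}$. Call $s$ \emph{good} if each pair of solutions started in $\mathcal C_s$ at time $s$ lies in $\mathcal C_r$ at all times $r\ge s$. We claim that, at a good time,
\begin{equation}\label{good}
\tilde u^i_k(s,\tilde\bz)-u^i_k(s,\bz)\ge-\lambda(s)(\tilde z^i_k-z^i_k+\kappa)\quad\text{on }\mathcal C_s .
\end{equation}
Let $\delta X:=\tilde X^i_k-X^i_k\ge0$, $\delta Y:=\tilde Y^i_k-Y^i_k$ and $Q:=\delta Y+\lambda\,(\delta X+\kappa)$. By \eqref{onesided}, $Q_T\ge0$ and the drift of $\delta Y$ is at most $\ell(\delta X+|\delta Y|+\kappa)$. When $Q<0$ we have $\delta Y<0$, hence $\frac{d}{dr}\delta X\le\ell\,\delta X$. The drift of $Q$ is then at most
\[
\ell|Q|+(\lambda'+2\ell\lambda+\ell)(\delta X+\kappa)\le\ell|Q| .
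\]
So, if $Q_s<0$, the process $e^{\ell r}Q_r$ is a supermartingale until it hits zero, which it does by time $T$. This contradicts optional stopping, and \eqref{good} follows.

Let $s_*$ be the infimum of the $s$ such that all times in $[s,T]$ are good. By continuity, \eqref{good} holds on $[s_*,T]$. Hence, at a point of $\mathcal C_s$ where $\tilde z^i_k-z^i_k=\theta(s)$,
\[
b_k(\tilde z^i,\tilde u^i)-b_k(z^i,u^i)-\theta'(s)\ge-C_0(\theta+\kappa)+2C_0(\theta+\kappa)\ge C_0\kappa .
\]
The decoupling fields are uniformly continuous, so the left side remains positive at such points for $s$ slightly smaller than $s_*$. The paths of $\tilde X^j-X^j$, $j\in I$, are $C^1$, so these times are good too. Therefore all times are good, and \eqref{good} gives the result with $K_0:=\max(e^{2C_0T},2\lambda(0))$.
\end{proof}

Add to the $N$-player game an \emph{observer}: a player with an independent noise and environment $m_\bx$, who appears in nobody else's environment. Let $\hat u^N(t,y;\bx)$ be the decoupling field of the observer, whose position is $y$. It is symmetric in $\bx$.

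\begin{lem}\label{fields}
There is $\Lambda$, independent of $N$ and $\mu$, such that all the fields $\hat u^N(t,\cdot\,;\bx)$ and $u^\mu(t,\cdot)$ belong to
\[
\cV:=\{A:\ A\text{ is cooperative, $\Lambda$-Lipschitz, and }|A|\le M\}.
\]
Moreover:
\begin{itemize}
\item[(a)] $\|u^\mu(s)-u^\mu(s')\|_\infty\le C|s-s'|^{1/2}$.
\item[(b)] A player $(X,Y)$ of any system, with environment $\nu_s=\nu^i(s,\bX_s)$, satisfies
\[
|Y_s-u^\mu(s,X_s)|\le C\,\E\Big[\dd(\nu_T,\mu_T)+\int_s^T\dd(\nu_r,\mu_r)\,dr\,\Big|\,\mathcal F_s\Big].
\]
\item[(c)] If $\mu^n$ are equilibria from $(t_n,m_n)\to(t,m)$, then along a subsequence $\mu^n\to\mu$ and $u^{\mu^n}\to u^\mu$ uniformly, where $\mu$ is an equilibrium from $(t,m)$.
\end{itemize}
\end{lem}

\begin{proof}
Apply It\^o's formula to $\hat u^N(s,y+\sigma W_{s-t};\bX_s)$, with $W$ independent of $\bX$, and differentiate the Gaussian kernel in $y$. This gives
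\[
\|D_y\hat u^N(t)\|_\infty\le C+C\int_t^T(s-t)^{-1/2}\big(1+\|D_y\hat u^N(s)\|_\infty\big)ds ,
\]
and the singular Gronwall lemma provides $\Lambda$. Cooperativity is Theorem~\ref{nocross} with $\kappa=0$. The same arguments apply to $u^\mu$.

Claim (a) follows from \eqref{fbsde} and the Lipschitz bound. By \eqref{hjb}, the drift of $Y_s-u^\mu(s,X_s)$ is bounded by $C|Y_s-u^\mu(s,X_s)|+\ell\,\dd(\nu_s,\mu_s)$, which gives (b). In particular $\|u^\mu-u^{\mu'}\|_\infty\le C\sup_s\dd(\mu_s,\mu'_s)$. The flows in (c) are tight and equicontinuous, so (c) follows from the Arzel\`a--Ascoli theorem.
\end{proof}

The class $\cV$ is convex, stable under suprema and infima, and compact for locally uniform convergence. The next estimates take the place of equicontinuity in the measure, which fails at a shock.

\begin{prop}
For all $N\ge2$, $\delta\in(0,1]$, $t,t'\in[0,T]$ and $\bx,\bx'\in(\R^d)^N$,
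\begin{gather}
\hat u^N\big(t,x^i;\bx-\tfrac CN\big)-\tfrac CN\le u^{N,i}(t,\bx)\le\hat u^N\big(t,x^i;\bx+\tfrac CN\big)+\tfrac CN,\label{link}\\
\hat u^N(t,\cdot\,;\bx)\le\hat u^N(t',\cdot\,;\bx')+C\delta+C\delta^{-2}\big(\dd_+(m_\bx+\delta,m_{\bx'})+|t-t'|^{1/2}\big).\label{equi}
\end{gather}
\end{prop}

\begin{proof}
For \eqref{link}, compare the game with the game plus observer. In the latter, give the label $i$ to the observer and leave the original player $i$ out of $I=\{1,\dots,N\}$. Theorem~\ref{nocross} applies in both directions with $\kappa=2/N$. It remains to note that $\hat u^N$ is Lipschitz in $y$ and, by the same theorem with $\kappa=0$, nondecreasing in $\bx$.

For \eqref{equi}, let first $t=t'$. Since $|\hat u^N|\le M$, we may assume $\dd_+(m_\bx+\delta,m_{\bx'})\le\delta^2/(8K_0)$. An optimal coupling is given by a permutation. After relabelling, Markov's inequality gives $x^j+\delta/2\le x'^j$ for all but a fraction $\delta/(4K_0)$ of the players. Let $I$ consist of the ordered players and of the observer, placed at $y$ and $y+\delta/2$. Theorem~\ref{nocross} with $\kappa=\delta/(2K_0)$ gives the claim. The general case follows because, for $s\le s'$ and $\bX_s=\bx$, both $|\hat u^N(s,y;\bx)-\E\,\hat u^N(s',y;\bX_{s'})|$ and $\E\,\dd(m_\bx,m_{\bX_{s'}})$ are at most $C\sqrt{s'-s}$.
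\end{proof}

\subsection{Admissible solutions of the master equation}\label{SubMaster}

We describe a discontinuous solution of \eqref{MAS} through its lower and upper envelopes.

\begin{defn}\label{adm}
Let $U^-\le U^+$ be maps from $[0,T]\times\cP$ to $\cV$ such that, for each $x$, $U^-(\cdot)(x)$ is lower and $U^+(\cdot)(x)$ is upper semicontinuous. The pair is an \emph{admissible solution} if the following conditions hold.
\begin{itemize}
\item[(i)] \emph{Monotonicity.} $U^+(t,m)\le U^-(t,m')$ whenever $m+r\le m'$ for some $r>0$.
\item[(ii)] \emph{Equilibrium.} For each $(t,m)$ and each sign, there is an equilibrium $\mu$ from $(t,m)$ with $u^\mu(t)=U^\pm(t,m)$ and
\begin{equation}\label{between}
U^-(s,\mu_s)\le u^\mu(s)\le U^+(s,\mu_s),\qquad s\in[t,T].
\end{equation}
\item[(iii)] \emph{Jump condition.} There is $K$ such that the following holds for all $(t,m)$, all $0<h\le\min(1/K,T-t)$ and all $A\le B$ in $\cV$. With $\mathcal B_h(m):=\{m':\dd(m',m)\le K\sqrt h\}$,
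\begin{align}
\left.\begin{aligned}&U^+(t+h,\cdot)\le B\text{ on }\mathcal B_h(m)\\&U^+\big(t+h,\Phi_h^{b[A,B]}m+Kh^{3/2}\big)\le A\end{aligned}\right\}&\Longrightarrow\ U^+(t,m)\le P_hA+Kh,\label{Jp}\\
\left.\begin{aligned}&U^-(t+h,\cdot)\ge A\text{ on }\mathcal B_h(m)\\&U^-\big(t+h,\Phi_h^{b[A,B]}m-Kh^{3/2}\big)\ge B\end{aligned}\right\}&\Longrightarrow\ U^-(t,m)\ge P_hB-Kh.\label{Jm}
\end{align}
\end{itemize}
The \emph{shock set} is $\Sigma:=\{(t,m):U^-(t,m)\ne U^+(t,m)\}$.
\end{defn}

Condition (iii) says that a discontinuity between $A$ and $B$ is carried by the drift $b[A,B]$. For $L=\frac12|\alpha|_2^2$, this drift is the midpoint of the two controls.

\begin{thm}\label{master}
There is exactly one admissible solution. For every $(t,m)$, the set of $r\in\R$ such that $(t,m+r)\in\Sigma$ is at most countable.
\end{thm}

Uniqueness is proved in Subsection~\ref{SubUnique} and existence in Subsection~\ref{SubConv}. We first collect some facts about flows. Let $\cW$ be the class of cooperative fields that are bounded by $\ell$ and Lipschitz with constant $\Lambda_1:=\ell(1+\Lambda)$. It contains $b[A,B]$ for $A,B\in\cV$.

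Let $w'(s,\cdot)$ be cooperative and $\Lambda_1$-Lipschitz. Suppose that $Z'$ has drift $w'(s,Z')$, and that $Z$ has the same noise and a bounded drift $\beta_s$. Then $D:=|(Z-Z')^+|$ satisfies
\begin{equation}\label{F1}
\tfrac{d}{ds}D_s\le\Lambda_1D_s+|(\beta_s-w'(s,Z_s))^+|\quad\text{for a.e. }s.
\end{equation}
Indeed, if $D=Z_k-Z'_k$, then $Z'\ge Z-D$ with equality in coordinate $k$, so that $w'_k(s,Z')\ge w'_k(s,Z)-\Lambda_1D$. Applying this to a translate of $Z$ we get, for any real $C^1$ function $\theta$,
\begin{equation}\label{F2}
m+\theta(t)\le m',\quad w+\theta'+\Lambda_1|\theta|\le w'\quad\Longrightarrow\quad\Phi^w_{t,s}m+\theta(s)\le\Phi^{w'}_{t,s}m'.
\end{equation}

\begin{lem}\label{order}
Let $U^\pm$ be as in Definition~\ref{adm}, but assume only condition (i).
\begin{itemize}
\item[(a)] $U^-$ and $U^+$ are nondecreasing in $m$. As $r\to0^\pm$, both $U^-(t,m+r)$ and $U^+(t,m+r)$ tend to $U^\pm(t,m)$. They coincide for all but countably many $r$.
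\item[(b)] Let $\gamma$ and $\mu$ be flows with $\cW$-valued drifts $w(s)\le b[U^+(s,\gamma_s)]$ and $w'(s)\ge b[U^-(s,\mu_s)]$, respectively. If $\gamma_t+r\le\mu_t$ with $r>0$, then $\gamma_s+re^{-\Lambda_1(s-t)}\le\mu_s$ for all $s\ge t$.
\item[(c)] If (ii) also holds and $(t_n,m_n)\to(t,m)$, then the sequences $U^\pm(t_n,m_n)$ are relatively compact for the uniform norm. Consequently, uniformly on $\R^d$,
\[
U^-(t,m)-o(1)\le U^\pm(t_n,m_n)\le U^+(t,m)+o(1).
\]
\end{itemize}
\end{lem}

\begin{proof}
If $m\le m'$ and $r>0$, then $U^+(t,m)\le U^-(t,m'+r)\le U^+(t,m'+r)$. Together with semicontinuity and the mirror inequalities, this gives the first two claims of (a). For the third, fix $k$ and a rational $x$: as $r$ varies, the intervals with endpoints $U^\pm_k(t,m+r)(x)$ have disjoint interiors.

The inequality in (b) is a closed condition in $s$. Suppose it holds at some time. As the drifts are bounded, $\gamma_s+r'\le\mu_s$ for some $r'>0$ during a short time afterwards. There $w\le w'$ by (i), and \eqref{F2} extends the inequality. Finally, (c) follows from (ii) and Lemma~\ref{fields}(a),(c).
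\end{proof}

\begin{lem}\label{upper}
Let $c:[0,T]\times\cP\to\cW$ be nondecreasing in $m$ and, for each $x$, upper semicontinuous. Set
\[
c_n(s,m):=\sup_{s',m'}\big\{c(s',m')-n|s-s'|-n\,\dd_+(m',m)\big\}.
\]
Given $(t,m)$, let $\gamma^n$ be the flow from $(t,m)$ with drift $c_n(s,\gamma^n_s)+1/n$. Then $\gamma^n$ decreases to a flow $\gamma$ with drift $c(s,\gamma_s)$.
\end{lem}

\begin{proof}
We have $c_n\in\cW$, $c\le c_{n+1}\le c_n$, and
\begin{equation}\label{cn}
c_n(s,m)\le c_n(s',m')+n|s-s'|+n\,\dd_+(m,m').
\end{equation}
So the McKean--Vlasov equation for $\gamma^n$ is well posed. Let $Z^n$ be its solution, with the same initial state and noise for all $n$. By \eqref{F1}, \eqref{cn} and Gronwall's lemma, $\E|(Z^{n+1}_s-Z^n_s)^+|=0$. Thus $Z^n$ decreases to a process with laws $\gamma_s$, and $c_n(s,\gamma^n_s)\ge c(s,\gamma_s)$.

If $\dd_+(m'_n,\gamma_s)\to0$, then $m'_n$ lies below a sequence converging to $\gamma_s$, obtained by taking the maximum in an optimal coupling. Monotonicity and semicontinuity then give $\limsup_nc_n(s,\gamma^n_s)\le c(s,\gamma_s)$. We conclude by dominated convergence.
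\end{proof}

A \emph{characteristic} is a flow $\mu$ whose drift is $\cW$-valued and lies between $b[U^-(s,\mu_s)]$ and $b[U^+(s,\mu_s)]$. Lemma~\ref{upper} with $c=b[U^+]$ gives a characteristic $\overline\gamma^{\,t,m}$ from $(t,m)$. Its mirror image with $c=b[U^-]$ gives another one, $\underline\gamma^{t,m}$.

\subsection{Uniqueness of the admissible solution}\label{SubUnique}

We compare one solution with a translate of another. Several shocks may meet at the point of contact, so the jump condition cannot be applied to the total jump there. Instead, we follow the lowest shock that exceeds a given level.

\begin{proof}[Proof of Theorem~\ref{master}: uniqueness]
Let $U^\pm$ and $V^\pm$ be admissible. Condition (iii) becomes weaker as $K$ grows, so we use a common $K>\sigma\sqrt d$. For small $h$, a flow from $m$ with bounded drift then lies in $\mathcal B_h(m)$ after time $h$, even when translated by $\pm Kh^{3/2}$.

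Fix $(t_1,m_1)$ and $\delta_0>0$. Let $\rho:=\delta_0/(4\ell)$, and let $\delta$ solve
\[
\delta'+\Lambda_1\delta=-\delta_0,\qquad\delta(T)=\delta_0 .
\]
For $t\ge t_1$, let $\cK_t$ be the set of measures that can be coupled with $\Phi^0_{t-t_1}m_1$ at distance at most $\ell(t-t_1)$ almost surely. The set $\{(t,m):m\in\cK_t\}$ is compact, and flows with drift bounded by $\ell$ do not leave it. We claim that
\begin{equation}\label{claim}
\sup\big(U^+(t,m)-V^-(t,m+\delta(t))\big)<\rho,\qquad t\in[t_1,T],\quad m\in\cK_t .
\end{equation}
Letting $\delta_0\to0$ then gives $U^+\le V^+$ at $(t_1,m_1)$. By symmetry $U^+=V^+$, and Lemma~\ref{order}(a) gives $U^-=V^-$.

At $t=T$ both solutions equal $g$, so \eqref{claim} holds. If it fails somewhere, Lemma~\ref{order}(c) shows that there is a largest time $t_0<T$ at which it fails, say at $m_0\in\cK_{t_0}$. Set
\[
m'_0:=m_0+\delta(t_0),\qquad V_0:=V^-(t_0,m'_0),\qquad A:=(V_0+2\rho)\wedge M .
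\]
All the terms $o(1)$ below are uniform on $\R^d$, by Lemma~\ref{order}(c).

\emph{Step 1: a path issued from the contact point.} Let $\gamma^n$ and $\gamma$ be the flows from $(t_0,m_0)$ given by Lemma~\ref{upper} for
\[
c(s,m):=b\big[A\wedge U^+(s,m),\,U^+(s,m)\big]\le b[U^+(s,m)] .
\]
Take $t_0\le s<s'$ and $r>0$. Let $\mu$ be the equilibrium from $(s,\gamma_s+r)$ given by (ii) with the sign $+$. By Lemma~\ref{order}(b), $\mu_{s'}$ lies above a positive translate of $\gamma_{s'}$. Hence $u^\mu(s')\ge U^+(s',\gamma_{s'})$, by (i) and \eqref{between}. Using Lemma~\ref{fields}(a) and letting $r\to0$, we obtain
\[
U^+(s,\gamma_s)\ge U^+(s',\gamma_{s'})-C\sqrt{s'-s}.
\]
Therefore $U^+(s,\gamma_s)$ has a pointwise limit $B\in\cV$ as $s\downarrow t_0$. The convergence is uniform by Lemma~\ref{order}(c).

\emph{Step 2: $B\le V_0+\rho$.} For small $h$, set
\[
A_h:=\inf_{\mathcal B_h(m'_0)}V^-(t_0+h,\cdot),\qquad B_h:=A_h\vee V^-\big(t_0+h,\gamma_{t_0+h}+\delta(t_0+h)\big).
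\]
Then $A_h\ge A-2\rho-o(1)$. Since \eqref{claim} holds after $t_0$, also $B_h\ge B-\rho-o(1)$. So the drift of $\gamma$ on $(t_0,t_0+h]$ is at most
\[
b[A,B]+o(1)\le b[A_h,B_h]+\delta_0/2+o(1).
\]
Applying \eqref{F2} with $\theta(s)=\delta(s)+K\sqrt h\,(s-t_0)$, we find
\[
\gamma_{t_0+h}+\delta(t_0+h)\le\nu_h:=\Phi_h^{b[A_h,B_h]}m'_0-Kh^{3/2}.
\]
As $\nu_h\in\mathcal B_h(m'_0)$, it follows that $V^-(t_0+h,\nu_h)\ge B_h$. Now \eqref{Jm} gives $V_0\ge P_hB_h-Kh$, and we let $h\to0$.

\emph{Step 3: $U^+(t_0,m_0)\le B$.} Fix $\eps\in(0,\rho/3)$. Choose $t_2>t_0$ so close to $t_0$ that $U^+(t_2,\gamma_{t_2})\le B+\eps/2$ and
\[
Q_s:=P_{t_2-s}B+2\eps+(K+1)(t_2-s)\le B+3\eps,\qquad s\in[t_0,t_2].
\]
Then fix $n$ such that $U^+(t_2,\gamma^n_{t_2})\le B+\eps$. It suffices to prove that $\sup(U^+(s,\gamma^n_s)-Q_s)<0$ on $[t_0,t_2]$. Otherwise, let $s<t_2$ be the largest time at which this fails. Put $m:=\gamma^n_s$ and redefine
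\[
A_h:=U^+(s+h,\gamma^n_{s+h}),\qquad B_h:=\sup_{\mathcal B_h(m)}U^+(s+h,\cdot).
\]
For small $h$ we have $A_h\le B_h\le U^+(s,m)+o(1)$. By Step~2, $A_h\le Q_{s+h}\le V_0+2\rho$, so that $A_h\le A$. Hence, by \eqref{cn},
\[
b[A_h,B_h]\le c(s,m)+o(1)\le c_n(r,\gamma^n_r)+o(1),\qquad r\in[s,s+h].
\]
The flow $\gamma^n$ has the extra drift $1/n$. So \eqref{F2} gives $\Phi_h^{b[A_h,B_h]}m+Kh^{3/2}\le\gamma^n_{s+h}$ for small $h$. Thus \eqref{Jp} applies, and
\[
U^+(s,m)\le P_hQ_{s+h}+Kh=Q_s-h .
\]
This contradicts the choice of $s$.

\emph{Step 4: conclusion.} By (ii), there are equilibria $\mu$ from $(t_0,m_0)$ and $\mu'$ from $(t_0,m'_0)$, satisfying \eqref{between} for $U^\pm$ and $V^\pm$ respectively, with $u^\mu(t_0)=U^+(t_0,m_0)$ and $u^{\mu'}(t_0)=V_0$. Steps 2 and 3 give $u^\mu(t_0)\le u^{\mu'}(t_0)+\rho$. As long as $u^\mu\le u^{\mu'}+2\rho$, \eqref{F2} yields $\mu_s+\delta(s)\le\mu'_s$. For such $s>t_0$, \eqref{claim} then gives the better bound
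\[
u^\mu(s)\le U^+(s,\mu_s)\le V^-(s,\mu'_s)+\rho\le u^{\mu'}(s)+\rho .
\]
By Lemma~\ref{fields}(a), these inequalities persist up to time $T$. In particular $\mu\le\mu'$. Theorem~\ref{nocross}, for one player and $\kappa=0$, now gives $U^+(t_0,m_0)\le V_0$. So \eqref{claim} holds at $(t_0,m_0)$, a contradiction.
\end{proof}

\subsection{Convergence of the feedbacks}\label{SubConv}

We now construct the admissible solution as the limit of the games.

\begin{thm}[Convergence of feedbacks]\label{feedback}
Let $U^\pm$ be the admissible solution. If $(t_N,m_{\bx_N},x_N^{i_N})\to(t,m,y)$, then
\begin{equation}\label{relaxed}
U^-(t,m)(y)\le\liminf_Nu^{N,i_N}(t_N,\bx_N)\le\limsup_Nu^{N,i_N}(t_N,\bx_N)\le U^+(t,m)(y).
\end{equation}
In particular, the equilibrium controls converge if $(t,m)\notin\Sigma$.
\end{thm}

Take a dense sequence $(t_n,m_n)$ in $[0,T]\times\cP$, and configurations $\bx_{n,N}$ whose empirical measures tend to $m_n$ as $N\to\infty$. Every infinite set of integers has an infinite subset $\cN$ along which $\hat u^N(t_n,\cdot\,;\bx_{n,N})$ converges locally uniformly for each $n$. Fix such an $\cN$. Until the proof of Theorem~\ref{feedback}, limits are taken along $\cN$, and $U^+$ denotes
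\[
U^+(t,m):=\lim_{\eps\downarrow0}\ \sup\big\{\hat u^N(s,\cdot\,;\bx):\ N\in\cN,\ N^{-1}+|s-t|+\dd(m_\bx,m)<\eps\big\},
\]
the supremum being pointwise. Define $U^-$ in the same way with an infimum. These maps are $\cV$-valued and semicontinuous, and \eqref{link} gives \eqref{relaxed} along $\cN$.

They also satisfy (i). Let $m+r\le m'$ and $\delta<\min(r/2,1)$. Apply \eqref{equi} twice, passing through $(t_n,\bx_{n,N})$, where the limit in $N$ exists. Letting $(t_n,m_n)\to(t,m+\delta)$ gives $U^+(t,m)\le U^-(t,m')+2C\delta$, and $\delta$ is arbitrary.

\begin{lem}\label{pinch}
Start the game at $(t,\bx_N)$, where $m_{\bx_N}\to m$. For each $s\ge t$,
\[
\E\,\dd_+(\underline\gamma^{t,m}_s,m_{\bX_s})+\E\,\dd_+(m_{\bX_s},\overline\gamma^{\,t,m}_s)\longrightarrow0 .
\]
If $\underline\gamma^{t,m}=\overline\gamma^{\,t,m}=:\mu$, then $\mu$ is an equilibrium satisfying \eqref{between}, and
\begin{equation}\label{close}
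\max_j\E\sup_s|X^j_s-\tilde X^j_s|\longrightarrow0,
\end{equation}
where $\tilde X^j$ has drift $b[u^\mu]$ and the same initial state and noise as $X^j$.
\end{lem}

\begin{proof}
Take $c=b[U^+]$ in Lemma~\ref{upper} and fix $n$. Let $Z^j$ start at $x^j_N$, with noise $W^j$ and drift $c_n(s,\gamma^n_s)+1/n$. The $Z^j$ are independent, so $\E\,\dd(m_{\bm Z_s},\gamma^n_s)\to0$. By \eqref{F1} and \eqref{cn}, $\bar D:=\frac1N\sum_j|(X^j-Z^j)^+|$ satisfies
\[
\tfrac{d}{ds}\bar D_s\le(\Lambda_1+n)\bar D_s+n\,\dd(m_{\bm Z_s},\gamma^n_s)+\frac1N\sum_j\big|\big(b(X^j_s,Y^j_s)-c_n(s,m_{\bX_s})(X^j_s)\big)^+\big| .
\]
The terms of the last sum are bounded. By \eqref{relaxed} and the continuity of $c_n\ge c$, they tend to zero uniformly when $(m_{\bX_s},X^j_s)$ stays in a compact set. The drifts are bounded, so the random measures $m_{\bX_s}$ are tight, and the average tends to zero in mean. Gronwall's lemma gives $\E\,\dd_+(m_{\bX_s},\gamma^n_s)\to0$. Letting $n\to\infty$, and using the mirror argument, proves the first claim.

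If the two flows equal $\mu$, then $m_{\bX_s}\to\mu_s$ in probability. Lemma~\ref{fields}(b) and Gronwall's lemma give \eqref{close}. By the law of large numbers for the $\tilde X^j$, $\mu$ is an equilibrium. Lemma~\ref{fields}(b), applied to an observer started at $(s,y)$, shows that $\hat u^N(s,y;\bX_s)\to u^\mu(s,y)$ in probability. This implies \eqref{between}.
\end{proof}

\begin{prop}\label{equilibrium}
The pair $U^\pm$ satisfies condition (ii).
\end{prop}

\begin{proof}
For $r<r'$, Lemmas~\ref{pinch} and~\ref{order}(b) give
\[
\underline\gamma^{t,m+r}\le\overline\gamma^{\,t,m+r}\le\underline\gamma^{t,m+r'} .
\]
Integrating $\sum_k\arctan x_k$ in space and time, we see that the first two flows coincide for all but countably many $r$. After discarding countably many more, $U^-(t,m+r)=U^+(t,m+r)$. Lemma~\ref{pinch} then gives (ii) at $(t,m+r)$. Let $r\to0^\pm$ through such values, and use Lemmas~\ref{fields}(c) and~\ref{order}(a). The inequalities \eqref{between} pass to the limit by semicontinuity.
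\end{proof}

It remains to prove the jump condition. Over a short time, the adjoint variable of every player is at most about $(1-q)A+qB$, where $q$ is the probability that the population ends above the shock. Since $q$ is the same for all players, this turns the $Nd$ equations into one scalar inequality, which we treat with a barrier.

\begin{prop}\label{jump}
The pair $U^\pm$ satisfies condition (iii).
\end{prop}

\begin{proof}
We prove \eqref{Jp}, so assume its two hypotheses. The constants $C_1,\dots,C_5$ below depend only on the data, and $K$ is taken large in terms of them. The terms $O(\cdot)$ and $o(1)$ refer to $N\to\infty$, with everything else fixed.

Fix $y\in\R^d$. Let $\tilde m:=m+h^{3/2}$, and choose $\bx_N$ with $x^1_N=y$ and $m_{\bx_N}\to\tilde m$. Set
\[
w:=b[A,B]+C_1\sqrt h,\qquad\nu:=\Phi^w_h\tilde m .
\]
By \eqref{F1}, $\nu\le\Phi^{b[A,B]}_hm+Kh^{3/2}$. Hence $U^+(t+h,\mu)\le A$ for all $\mu\le\nu$. Let
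\[
\cL:=\partial_s+\sum_j\big(\tfrac{\sigma^2}2\Delta_{x^j}+b(x^j,u^{N,j})\cdot D_{x^j}\big).
\]

\emph{Step 1: localization.} With $C_2:=d(\sigma^2+\ell^2)+2$, define
\[
R(s,\bx):=\frac1N\sum_j|x^j-x^j_N|_2^2-C_2(s-t)-h,\qquad\Omega_N:=\{t\le s\le t+h,\ R\le0\},
\]
and $\mathcal E:=e^{C_5NR}$. For small $h$, we have $\cL R\le-1$ and $N|\nabla R|_2^2\le4(C_2+1)h$ on $\Omega_N$. Therefore, if $K$ is large,
\begin{equation}\label{exit}
\cL\mathcal E\le-\tfrac12C_5N\mathcal E\quad\text{on }\Omega_N .
\end{equation}
So the game started at $(s,\bx)\in\Omega_N$ leaves $\Omega_N$ before time $t+h$ with probability at most $\mathcal E(s,\bx)$. For large $N$, all the measures $m_\bx$ with $(s,\bx)\in\Omega_N$ lie in one compact set $\cK\subset\mathcal B_h(m)$.

\emph{Step 2: a smooth level function.} By Lemma~\ref{order}(c), the set
\[
\cK':=\{\mu\in\cK:\sup(U^+(t+h,\mu)-A)\ge h\}
\]
is compact. It contains no $\mu\le\nu$. By Strassen's theorem (see \cite{KKO}) and mollification, for each $\mu\in\cK'$ there is a nondecreasing $\varphi\in C^\infty_b$ with $\int\varphi\,d(\mu-\nu)>0$. By compactness, there are finitely many such $\varphi_l$, and a smooth nondecreasing $\psi$ vanishing on $(-\infty,0]$, such that $\sum_l\psi(\int\varphi_l\,d(\mu-\nu))\ge4$ on $\cK'$.

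Let $\varphi_l(s,x)$ solve $\partial_s\varphi+\frac{\sigma^2}2\Delta\varphi+w\cdot D\varphi=0$ with value $\varphi_l$ at time $t+h$. It is nondecreasing in $x$ by \eqref{F2}, and its gradient is bounded and continuous. Set
\[
S(s,\mu):=\sum_l\psi\Big(\int\varphi_l(s,\cdot)\,d\mu-\int\varphi_l\,d\nu\Big)-1-\frac{s-t}h .
\]
Then $S(t,\tilde m)=-1$, and $S(t+h,\cdot)\ge2$ on $\cK'$. The derivative $D_mS=\sum_l\psi'(\cdots)D\varphi_l$ is nonnegative. Let $\Gamma(s,\mu):=\int|D_mS|_2^2\,d\mu$. Evaluating at $\mu=m_\bx$, we have $N|\nabla S|_2^2=\Gamma$ and
\begin{equation}\label{LS}
\cL S=-\frac1h+\frac1N\sum_jD_mS(x^j)\cdot\big(b(x^j,u^{N,j})-w(x^j)\big)+O(1/N).
\end{equation}

\emph{Step 3: reduction to one unknown.} Let
\[
\chi(\bx):=1\wedge(2S(t+h,m_\bx)-1)^+,\qquad q(s,\bx):=\E_{s,\bx}\,\chi(\bX_{t+h}),
\]
so that $\cL q=0$. We know that $U^+(t+h,\cdot)\le B$ on $\cK$, and that $U^+(t+h,\cdot)\le A+h$ on $\cK\cap\{S(t+h,\cdot)\le1\}$. By \eqref{relaxed}, for $(t+h,\bx)\in\Omega_N$,
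\[
u^{N,j}(t+h,\bx)\le(1-\chi(\bx))A(x^j)+\chi(\bx)B(x^j)+h+o(1),
\]
where the error is bounded, and tends to zero uniformly for bounded $x^j$. By \eqref{fbsde} and Step~1 we obtain, on $\Omega_N$,
\begin{equation}\label{mixture}
u^{N,j}(s,\bx)\le\E_{s,\bx}\big[(1-\chi)A(X^j_{t+h})+\chi B(X^j_{t+h})\big]+(1+\ell)h+2M\mathcal E+e^j_N .
\end{equation}
Here $\chi=\chi(\bX_{t+h})$ and $e^j_N=e^j_N(s,\bx)\ge0$. By tightness, $\frac1N\sum_je^j_N\to0$ uniformly on $\Omega_N$, and $e^1_N(t,\bx_N)\to0$.

The expectation in \eqref{mixture} is at most $((1-q)A+qB)(x^j)+C\sqrt h$. We choose $C_1:=\ell(C+1+\ell)$, with this $C$. Set $C_3:=2M\ell\sqrt d$ and
\[
\beta(\tau;s,\mu):=\int D_mS\cdot\big(b[(1-\tau)A+\tau B]-b[A,B]\big)\,d\mu,\qquad\tau\in[0,1].
\]
Since $D_mS\ge0$ and $b$ is nondecreasing in $p$, \eqref{LS} and \eqref{mixture} yield
\begin{equation}\label{scalar}
\cL S\le-\frac1h+\beta(q)+C_3\sqrt\Gamma\,\mathcal E+o(1)\quad\text{on }\Omega_N .
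\end{equation}
The function $\beta$ is continuous. In $\tau$ it is nondecreasing and $C_3\sqrt\Gamma$-Lipschitz. By the definition of $b[A,B]$, we have $\int_0^1\beta\,d\tau=0$.

\emph{Step 4: the profile of the shock.} For $\iota>0$, let $\Theta_0:=-2(\sigma^2\Gamma+\iota)^{-1}\int_0^\tau\beta$. This function is nonnegative and vanishes at $\tau=0$ and $\tau=1$. As $|\beta|\le C_3\sqrt\Gamma$,
\[
\big|\beta+\tfrac{\sigma^2}2\Gamma\,\partial_\tau\Theta_0\big|\le\frac{C_3\sqrt\iota}{2\sigma},\qquad\sqrt\Gamma\,\Theta_0\le\frac{2C_3}{\sigma^2}.
\]
By the Stone--Weierstrass theorem, $\partial_\tau\Theta_0$ is within $\eps$, on $[0,1]\times[t,t+h]\times\cK$, of a polynomial $\pi(\tau,\omega)$. Here $\omega=\omega(s,\mu)$ consists of $s$ and finitely many integrals of $C_c^\infty$ functions against $\mu$. We may assume $\int_0^1\pi\,d\tau=0$. Set
\[
\Theta(\tau,\omega):=\int_0^\tau\pi(\tau',\omega)\,d\tau'+3\eps\tau(1-\tau).
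\]
Since $|\int_0^\tau\pi-\Theta_0|\le2\eps\tau(1-\tau)$, the quotient $\Theta/(\tau(1-\tau))$ is a polynomial which is at least $\eps$ on the compact set considered. For $\iota$ and $\eps$ small,
\begin{equation}\label{tuned}
\big|\beta+\tfrac{\sigma^2}2\Gamma\,\partial_\tau\Theta\big|\le\frac1{4h},\qquad\sqrt\Gamma\,\Theta\le C_4:=\frac{2C_3}{\sigma^2}+1 .
\end{equation}
Define $\Pi(z,\omega)$ by $z=\int_{1/2}^{\Pi}d\tau/\Theta(\tau,\omega)$. It increases from $0$ to $1$, and $\partial_z\Pi=\Theta(\Pi,\omega)$ decays exponentially in $|z|$, uniformly in $\omega$. The first two $\omega$-derivatives of $1/\Theta$ are $O(1/\Theta)$. Implicit differentiation therefore shows that $D_\omega\Pi$, $D^2_\omega\Pi$ and $\partial_zD_\omega\Pi$ are $O((1+z^2)\partial_z\Pi)$. Hence $\Pi_N(s,\bx):=\Pi(NS(s,m_\bx),\omega(s,m_\bx))$ satisfies
\begin{equation}\label{LPi}
\cL\Pi_N=N\Theta(\Pi_N)\Big[\cL S+\tfrac{\sigma^2}2\Gamma\,\partial_\tau\Theta(\Pi_N)+O\Big(\frac{1+(NS)^2}N\Big)\Big].
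\end{equation}

\emph{Step 5: the barrier.} Take $C_5:=4C_3C_4$, and any $\eta>0$ with $2\eta C_3\sup\sqrt\Gamma\le1/(4h)$. We claim that, for large $N$,
\[
q<\bar q:=\Pi_N+\mathcal E+\eta(1+t+h-s)\quad\text{on }\Omega_N .
\]
This holds where $R=0$, since $\mathcal E=1$ there. It holds at $s=t+h$, because $\chi>0$ forces $S>1/2$. If the claim fails, there is a largest time at which $q=\bar q$ at some point. At that point $R<0$ and $\cL\bar q\ge\cL q=0$. Moreover,
\[
\beta(q)\le\beta(\Pi_N)+C_3\sqrt\Gamma\,(\mathcal E+2\eta).
\]
If $|NS|\le N^{1/4}$, then \eqref{scalar} and \eqref{tuned} bound the bracket in \eqref{LPi} by $-\frac1{2h}+o(1)+2C_3\sqrt\Gamma\,\mathcal E$. In that case $\cL\Pi_N\le2C_3C_4N\mathcal E$. If $|NS|>N^{1/4}$, then $\cL\Pi_N=o(1)$ by exponential decay. In both cases \eqref{exit} gives $\cL\bar q\le-\eta+o(1)$, a contradiction.

At $(t,\bx_N)$ we have $S\to-1$ and $R=-h$. As $\eta$ is arbitrarily small, $q(t,\bx_N)\to0$. Also $|X^1_{t+h}-y-\sigma(W^1_{t+h}-W^1_t)|\le\ell h$. By (i), \eqref{relaxed} and \eqref{mixture},
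\[
U^+(t,m)(y)\le U^-(t,\tilde m)(y)\le\liminf_Nu^{N,1}(t,\bx_N)\le P_hA(y)+(1+\ell+\Lambda\ell)h .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{master} and~\ref{feedback}]
By Propositions~\ref{equilibrium} and~\ref{jump}, the pair $U^\pm$ is admissible. This proves existence, and the claim on $\Sigma$ is in Lemma~\ref{order}(a). By uniqueness, $U^\pm$ does not depend on $\cN$. So every subsequence has a further subsequence along which \eqref{relaxed} holds with the same bounds, and \eqref{relaxed} follows for the full sequence.
\end{proof}

\subsection{Propagation of chaos}\label{SubChaos}

Start the $N$-player game at time $t$ from i.i.d.\ states with law $m$, independent of the noises. No moment condition on $m$ is needed.

\begin{thm}[Propagation of chaos]\label{chaos}
Let $(t,m)\notin\Sigma$. There is exactly one characteristic $\mu^*$ from $(t,m)$, and it is an equilibrium. Let $\tilde X^i$ be the i.i.d.\ processes with drift $b[u^{\mu^*}]$ and the same initial states and noises as the $X^i$. Then, for each $i$,
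\[
\lim_{N\to\infty}\E\Big[\sup_{s\in[t,T]}|X^i_s-\tilde X^i_s|+\sup_{s\in[t,T]}\dd(m_{\bX_s},\mu^*_s)\Big]=0 .
\]
\end{thm}

\begin{proof}
Take equilibria from $(t,m+r)$ as in (ii), and let $\mu^\pm$ be limit points as $r\to0^\pm$. By Lemma~\ref{order}(b), every characteristic from $(t,m)$ lies between $\mu^-$ and $\mu^+$. By Theorem~\ref{nocross}, $e:=u^{\mu^+}-u^{\mu^-}$ is nonnegative. By Lemma~\ref{order}(a), $e(t)=U^+(t,m)-U^-(t,m)=0$. Subtract the two equations \eqref{hjb}, and use \eqref{onesided} and the fact that $\partial_lu^{\mu^-}_k\ge0$ for $l\neq k$. This gives
\[
\partial_se_k+\tfrac{\sigma^2}2\Delta e_k+b[u^{\mu^+}]\cdot De_k\le Ce_k .
\]
If $Z$ has drift $b[u^{\mu^+}]$, then $\exp(-Cs)\,e_k(s,Z_s)$ is a nonnegative supermartingale starting from zero. As $Z_s$ has full support for $s>t$, we get $e=0$ on $[t,T]$. Thus $\mu^-=\mu^+=:\mu^*$, and this flow is the only characteristic.

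In particular $\underline\gamma^{t,m}=\overline\gamma^{\,t,m}=\mu^*$. Since every subsequence contains a set $\cN$, \eqref{close} holds along the full sequence. The initial empirical measures converge to $m$ almost surely, so we can apply it conditionally on the initial states. The bound $|X^i-\tilde X^i|\le2\ell T$ allows us to remove the conditioning. The law of large numbers for the paths $\tilde X^i$ completes the proof.
\end{proof}

\subsection{Potential games, and an example without potential}\label{SubPot}

Let $d=1$ and $\sigma=\sqrt2$. Suppose that $F$ and $G$ are the linear derivatives of functionals $\mathcal F$ and $\mathcal G$, and that the smoothness and submodularity Assumptions~1.6 and~1.7 of \cite{DJS} hold. These imply (A1)--(A3), after extending the costs by continuity from $\cP_2$, the measures with finite second moment, to $\cP$. The associated control problem is to minimize
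\begin{equation}\label{mfc}
\int_t^T\Big(\int L(x,w(s,x))\,\mu_s(dx)+\mathcal F(\mu_s)\Big)ds+\mathcal G(\mu_T)
\end{equation}
over flows $\mu$ from $(t,m)$ with drift $w$. Its value is continuous in $(t,m)$, and its minimizers are equilibria. The set $\mathcal O$ of initial conditions with a unique and linearly stable minimizer is open and dense in $[0,T)\times\cP_2$ \cite{CS}. By \cite[Theorem~1.8]{DJS}, the $N$-player empirical measures converge to the minimizer if $(t,m)\in\mathcal O$ and $m$ has a moment of order greater than four. We can remove both the stability and the extra moment.

\begin{prop}\label{potential}
In this setting, suppose that \eqref{mfc} has a unique minimizer from $(t,m)\in[0,T)\times\cP_2$. Then $(t,m)\notin\Sigma$, and the minimizer is $\mu^*$.
\end{prop}

\begin{proof}
Take any $r$ with $(t,m+r)\notin\Sigma$. Since $\mathcal O$ is open and dense, Theorem~\ref{master} lets us approximate this point by points of $\mathcal O\setminus\Sigma$ with compactly supported measures. The characteristics from these points are minimizers, by Theorem~\ref{chaos} and the result just quoted. By Lemma~\ref{fields}(c) and semicontinuity, they converge, together with their drifts, to the characteristic from $(t,m+r)$. The latter is therefore a minimizer. Letting $r\to0^\pm$, we obtain minimizers $\mu^\pm$ from $(t,m)$ with $u^{\mu^\pm}(t)=U^\pm(t,m)$, and they are characteristics. By assumption they coincide, and both claims follow.
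\end{proof}

We end with games for which the limit can be computed. Let $d=1$, $L=\alpha^2/2$, $F=0$ and $G(x,m)=-x\,g(m)$, where $g$ is any nondecreasing Lipschitz function on $\cP$. The equilibria from $(t,m)$ have a constant drift $\alpha$, and correspond to the critical points of
\[
\mathcal J_{t,m}(\alpha):=\int_0^\alpha g\big(\Phi^0_{T-t}m+(T-t)\beta\big)\,d\beta-\frac{\alpha^2}2 .
\]

\begin{prop}
In this example $U^-(t,m)$ and $U^+(t,m)$ are constant fields, equal to the smallest and the largest global maximizer of $\mathcal J_{t,m}$.
\end{prop}

\begin{proof}
Define $U^\pm$ in this way; we check admissibility. Semicontinuity follows from the continuity of $\mathcal J$. Fix $(t,m)$. By the Lax--Oleinik formula (see \cite{Dafermos}), $U^\pm(s,\Phi^0_{s-t}m+r)$ are the one-sided limits in $r$ of the entropy solution $v(s,r)$ of
\[
\partial_sv+v\,\partial_rv=0,\qquad v(T,r)=g(\Phi^0_{T-t}m+r),
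\]
solved backward in time. Condition (i) is the comparison principle for this equation. Condition (ii) holds because a maximizer remains a maximizer along its straight characteristic.

Under the hypotheses of \eqref{Jp}, let $A_0:=\inf A$ and $B_0:=\inf B$. For large $K$ we have $v(t+h,r)\le B_0$ when $|r|\le2Mh$, and $v(t+h,r)\le A_0$ when $r\le h(A_0+B_0)/2+Kh^{3/2}$. Finite speed of propagation and comparison with the shock between $A_0$ and $B_0$ give $U^+(t,m)\le A_0\le P_hA$. The proof of \eqref{Jm} is symmetric.
\end{proof}

Take for instance $g(m)=(\int\tanh\,dm)\,\lambda$ with $\lambda>0$. The game has no potential, because $D_mD_xG(x,m,y)=-\lambda\tanh'(y)$ is not symmetric in $(x,y)$. For $t<T$ and large $\lambda$, the even function $\mathcal J_{t,\delta_0}$ has nonzero maximizers. So for small $r$ there are equilibria from $(t,\delta_r)$ with drifts of both signs, and the game selects the sign of $r$. The limit is thus neither always the smallest nor always the largest equilibrium.

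\section{Conclusions}\label{SectConcl}

For submodular games satisfying (A1)--(A3), on any time horizon, we have shown that:
\begin{enumerate}
\item the master equation has a unique admissible solution (Theorem~\ref{master});
\item the $N$-player feedbacks converge to it outside its shock set (Theorem~\ref{feedback});
\item from every initial condition outside this set, the players select a single mean field equilibrium (Theorem~\ref{chaos});
\item in the potential setting of Subsection~\ref{SubPot}, this equilibrium is the minimizer whenever the minimizer is unique (Proposition~\ref{potential}).
\end{enumerate}

The proof uses no differentiability of the solution in the measure, and it gives no rate of convergence. On the shock set, Lemma~\ref{pinch} confines the limit points between two characteristics, but does not determine their law; the limit can be random there, as in the model of \cite{DF}.

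Two further questions are not settled here. Theorem~\ref{nocross} relies on submodularity, so we do not prove the conjecture of \cite{DJS} for general potential games. It also relies on the open-loop structure, so closed-loop equilibria are not covered.

\end{document}
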